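\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\DeclareMathOperator{\divv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\dd}{\mathrm d}
\newcommand{\T}{\mathcal T}

\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}

\title{Uniqueness of solitons in resonant wave-mixing systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Solitary waves produced by the resonant interaction of $m\ge3$ waves solve the elliptic system $-\divv(A_j\nabla u_j)+a_ju_j=\prod_{i\ne j}u_i$ in $\R^d$. We prove that, up to translations, it has at most one positive solution vanishing at infinity. This holds in every dimension, for all $a_j>0$ and all positive definite matrices $A_j$. If the $A_j$ are multiples of the identity, the solution is also nondegenerate. In particular, the positive solitons of second-harmonic generation and of three-wave mixing are unique for all values of the parameters. The proof realizes a solution as the marginal of a Markov chain on a regular tree, and compares two such chains by means of an infinite system of stochastic differential equations.
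\end{abstract}

\section{Introduction}

\subsection{Framework and goal}

Much of the theory of the focusing nonlinear Schr\"odinger equation rests on the fact that
\begin{equation}\label{eq:NLS}
-\Delta u+u=u^p\quad\text{in }\R^d
\end{equation}
has only one positive decaying solution up to translations, and that translations account for the whole kernel of its linearization \cite{Kwong,Weinstein}. These properties identify the optimizers of the Gagliardo--Nirenberg inequality and are the starting point for stability and blow-up analysis. They are proved by reducing \eqref{eq:NLS} to a radial ordinary differential equation and counting zeros. This method does not carry over to general systems.

\paragraph{Resonant wave mixing.}
In an optical medium with quadratic response, a wave and its second harmonic can trap each other. The resulting solitons solve
\begin{equation}\label{eq:SHG}
-\Delta u+u=uv,\qquad -\Delta v+\beta v=\tfrac12u^2,
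\end{equation}
where $\beta>0$ encodes the phase mismatch. If three different waves take part, one obtains
\begin{equation}\label{eq:TW}
-\Delta u_1+a_1u_1=u_2u_3,\quad -\Delta u_2+a_2u_2=u_1u_3,\quad -\Delta u_3+a_3u_3=u_1u_2 .
\end{equation}
We refer to \cite{Buryak} for the physical background. For spatiotemporal solitons \cite{Malomed}, the Laplacians are replaced by different elliptic operators, and radial symmetry is lost.

Positive solutions of \eqref{eq:SHG} and \eqref{eq:TW} exist for $d\le5$; see \cite{HOT,NP,YCM,ZZS}. For \eqref{eq:SHG} with $d=1$, uniqueness is due to Lopes \cite{Lopes}. For $d\ge2$, the uniqueness results known to us concern special or perturbative values of the parameters, such as $\beta=1$, where \eqref{eq:SHG} reduces to \eqref{eq:NLS}; see \cite{HOT,ZZS}.

\paragraph{Goal.}
The problem is to decide whether these solitons are unique and nondegenerate for all values of the parameters. We show that they are. Our uniqueness theorem allows any number of waves and a different anisotropic operator for each of them.

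\subsection{Main results}

\paragraph{Setting.}
Let $d\ge1$ and $m\ge3$. For $j=1,\dots,m$ we assume:
\begin{enumerate}
\item[(H1)] $a_j>0$;
\item[(H2)] $A_j$ is a symmetric positive definite $d\times d$ matrix.
\end{enumerate}
Put $\Delta_j:=\divv(A_j\nabla\,\cdot\,)$ and consider
\begin{equation}\label{eq:sys}
-\Delta_ju_j+a_ju_j=f_j(u):=\prod_{i\ne j}u_i\quad\text{in }\R^d,\qquad j=1,\dots,m .
\end{equation}
A \emph{positive solution} is a solution $u\in C^2(\R^d;\R^m)$ whose components are strictly positive and tend to $0$ at infinity. In the subcritical range $(d-2)m<2d$, every $H^1$ solution with positive components is of this kind, by elliptic regularity.

\begin{main}[Uniqueness]\label{thm:unique}
Assume \textnormal{(H1)} and \textnormal{(H2)}. Any two positive solutions of \eqref{eq:sys} are translates of each other.
\end{main}

\begin{main}[Nondegeneracy]\label{thm:nondeg}
Assume in addition that every $A_j$ is a multiple of the identity, and let $u$ be a positive solution. If $\varphi\in C^2(\R^d;\R^m)$ tends to $0$ at infinity and
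\begin{equation}\label{eq:lin}
-\Delta_j\varphi_j+a_j\varphi_j=\sum_{i\ne j}\varphi_i\prod_{k\ne i,j}u_k,\qquad j=1,\dots,m,
\end{equation}
then $\varphi$ is a linear combination of $\partial_1u,\dots,\partial_du$.
\end{main}

\paragraph{Outline of the proof of Theorem \ref{thm:unique}.}
There are three steps.

\emph{Representation.} A positive solution defines a Markov chain on the $m$-regular tree. Each vertex $v$ carries a position $x_v\in\R^d$ with density proportional to $u_1\cdots u_m$, and each edge $e$ carries a Brownian lifetime $t_e=\exp\theta_e$. Given $\theta$, the positions form a Gaussian free field with a constant mean. Hence the law of $\theta$ determines $u$ up to a translation.

\emph{Dynamics.} The law of $\theta$ solves a stationary Fokker--Planck equation whose coefficients do not involve $u$. The superposition principle gives a solution of the corresponding Langevin equation with this law at all times. We prove pathwise uniqueness, which makes this solution compatible with the symmetries of the tree.

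\emph{Coupling.} We run the equation from two such laws with the same noise. The mass-transport principle shows that the drift is dissipative on average, so the two laws coincide.

The last step is quantitative, and this leads to Theorem \ref{thm:nondeg}.

\paragraph{Conclusion.}
For $d\le5$ and all positive parameters, each of \eqref{eq:SHG} and \eqref{eq:TW} has exactly one positive solution up to translations, and it is nondegenerate. The method requires the interaction to be a single monomial. We do not prove nondegeneracy for general matrices $A_j$.

\paragraph{Literature comparison.}
The closest earlier results are those in \cite{HOT,Lopes,ZZS} described above, which use variational, perturbative and ODE methods. Several of our tools come from probability. Branching representations of semilinear equations are classical \cite{McKean}, as is the correspondence between fixed-point equations and Markov chains on trees \cite{Zachary}; see also \cite{LZ}. Gaussian fields with random conductances are used for gradient models in \cite{BiSp,BrSp}. The second of these papers exploits the convexity of the log-determinant in the logarithms of the conductances, which underlies our Lemma \ref{lem:mono}. Proving uniqueness of invariant Gibbs measures by coupling Langevin dynamics is the method of Funaki and Spohn \cite{FS}. Transfer-current projections and mass transport are treated in \cite{BLPS,LP}. The superposition principle is due to Ambrosio, Figalli and Trevisan \cite{Figalli,Trevisan}. As in \cite[Sections 5 and 6]{ORS}, we combine it with pathwise uniqueness to obtain strong solutions with prescribed marginals.

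\paragraph{Organization.}
Sections \ref{sec:tree} and \ref{sec:SDE} construct the Markov chain and the Langevin dynamics. Theorems \ref{thm:unique} and \ref{thm:nondeg} are proved in Sections \ref{sec:unique} and \ref{sec:nondeg}. Section \ref{sec:ex} lists examples.

\subsection{Notation}

For a matrix $M$, $|M|$ is the Hilbert--Schmidt norm. The $L^2$ inner product is $\langle\cdot,\cdot\rangle$. The heat kernel $p_j(t,\cdot)$ of $\Delta_j$ is the centered Gaussian density with covariance $2tA_j$. We put $a:=\min_ja_j$ and fix $\varepsilon>0$ with $8\varepsilon^2|A_j|<a_j$ for all $j$. Then
\begin{equation}\label{eq:expmom}
\int_0^\infty\!\!\int_{\R^d}\exp(2\varepsilon|x|-a_jt)\,p_j(t,x)\,\dd x\,\dd t<\infty .
\end{equation}
For $d=1$, ``radial'' means even.

\section{The wave-mixing system as a Markov chain on a tree}\label{sec:tree}

\subsection{Integral formulation}

\begin{lemma}[Decay]\label{lem:decay}
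Let $\varphi\in C^2(\R^d;\R^m)$ tend to $0$ at infinity. Suppose that, outside some ball $\{|x|\le R\}$,
\[
|-\Delta_j\varphi_j+a_j\varphi_j|\le\frac a2\max_i|\varphi_i|\quad\text{for all }j .
\]
Then $|\varphi(x)|\le C\exp(-2\varepsilon|x|)$.
\end{lemma}

\begin{proof}
For a unit vector $\omega$, let $g(x):=\|\varphi\|_\infty\exp(2\varepsilon(R-\omega\cdot x))$. It suffices to show $|\varphi_j|\le g$. Otherwise the maximum of $\pm\varphi_j(x)-g(x)$ over $j$, $x$ and the sign is positive, and it is attained at a point with $|x|>R$. At this point $\pm\varphi_j=\max_i|\varphi_i|>g$ and
\[
\Delta_j(\pm\varphi_j)\le\Delta_jg\le4\varepsilon^2|A_j|g<\frac{a_j}2\max_i|\varphi_i| .
\]
This contradicts the hypothesis.
\end{proof}

Since $m\ge3$, the lemma applies to positive solutions of \eqref{eq:sys} and to the functions $\varphi$ in Theorem \ref{thm:nondeg}.

For Theorem \ref{thm:nondeg} we need a slightly larger class of equations. Given $w\in C_c^\infty(\R;\R^m)$, put
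\[
k_j(t,x):=\exp\bigl(-a_jt+w_j(\log t)\bigr)p_j(t,x),\qquad G_j^wg:=\int_0^\infty k_j(t,\cdot)*g\,\dd t .
\]
Thus $G_j:=G_j^0=(-\Delta_j+a_j)^{-1}$.

\begin{definition}[$w$-solutions]
A continuous function $u:\R^d\to(0,\infty)^m$ is a \emph{$w$-solution} if $|u(x)|\le C\exp(-\varepsilon|x|)$ and $u_j=G_j^wf_j(u)$ for all $j$.
\end{definition}

The operator $-\Delta_j+a_j$ is injective on tempered distributions. By Lemma \ref{lem:decay}, every positive solution of \eqref{eq:sys} is therefore a $0$-solution. Until the end of Section \ref{sec:SDE} we fix a $w$-solution $u$ and write
\[
f_j:=f_j(u),\qquad Z:=\int\prod_ju_j\,\dd x,\qquad \rho:=Z^{-1}\prod_ju_j,\qquad \bar x:=\int x\rho\,\dd x .
\]

\subsection{The associated Markov chain}

Let $\Gamma$ be the group generated by $\sigma_1,\dots,\sigma_m$ subject only to $\sigma_j^2=o$, where $o$ is the identity. Its Cayley graph is the $m$-regular tree. The edges are the pairs $\{v,v\sigma_j\}$, and such an edge has \emph{color} $j$. We denote the edge set by $E$ and put $e_j:=\{o,\sigma_j\}$. For an edge $e$ of color $j$ we write $a_e,A_e,k_e,w_e$ for $a_j,A_j,k_j,w_j$.

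The group $\Gamma$ acts by left multiplication and preserves colors. A random object on the tree is \emph{invariant} if its law is preserved by this action. If $(M(e,e'))_{e,e'\in E}$ is invariant and nonnegative, then the \emph{mass-transport principle} holds:
\begin{equation}\label{eq:MTP}
\sum_{j}\E\sum_{e'}M(e_j,e')=\sum_j\E\sum_{e'}M(e',e_j).
\end{equation}
Indeed, every edge of color $i$ equals $\gamma e_i$ for exactly two $\gamma\in\Gamma$, and $\E M(e_j,\gamma e_i)=\E M(\gamma^{-1}e_j,e_i)$. The identity extends to signed $M$ if it is finite for $|M|$.

We now define positions $(x_v)_{v\in\Gamma}$ and lifetimes $(t_e)_{e\in E}$. Let $x_o$ have density $\rho$. Suppose that $e=\{v,v'\}$ has color $j$, with $v$ closer to $o$, and that $x_v=x$. Independently of all other choices, draw $(t_e,x_{v'})$ from the density
\[
(t,y)\mapsto k_j(t,x-y)f_j(y)/u_j(x).
\]
It has total mass one because $u_j=G_j^wf_j$. Fix an arbitrary orientation $(e^-,e^+)$ of each edge and put
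\[
\theta_e:=\log t_e,\qquad z_e:=(2t_eA_e)^{-1/2}(x_{e^+}-x_{e^-}).
\]
We denote by $\mu$ the law of $\theta$ on $\R^E$.

\begin{lemma}[Properties of the chain]\label{lem:chain}\
\begin{enumerate}[(i)]
\item The positions and lifetimes in any finite subtree $T$ have joint density
\begin{equation}\label{eq:dens}
Z^{-1}\prod_{e\subset T}k_e(t_e,x_{e^+}-x_{e^-})\prod_{(v,j):\,v\in T,\ v\sigma_j\notin T}u_j(x_v).
\end{equation}
In particular, $(\theta,x)$ is invariant, and $(t_{e_j},x_o,x_{\sigma_j})$ has density
\begin{equation}\label{eq:edge}
(t,x,y)\mapsto Z^{-1}f_j(x)k_j(t,x-y)f_j(y).
\end{equation}
\item The variables $x_v,t_e,\theta_e,z_e$ have finite moments of all orders, and $t_e^{-1/2}z_e\in L^{3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For subtrees containing $o$, formula \eqref{eq:dens} follows by adding one edge at a time. Integrating out any leaf together with its edge gives the same formula for the smaller tree, since $G_j^wf_j=u_j$. Hence \eqref{eq:dens} holds for all finite subtrees. It does not refer to the root, which proves invariance.

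Each $x_v$ has the exponentially decaying density $\rho$. By \eqref{eq:edge} and $f_j\in L^1\cap L^\infty$, the density of $(t_e,z_e)$ is at most $C\exp(-at-|z|^2/2)$. This gives (ii).
\end{proof}

\subsection{The positions given the lifetimes}

For $\theta\in\R^E$ and finitely supported $g:\Gamma\to\R^d$, define $D_\theta g\in\ell^2(E;\R^d)$ by
\[
D_\theta g(e):=\bigl(2\exp(\theta_e)A_e\bigr)^{-1/2}\bigl(g(e^+)-g(e^-)\bigr).
\]
The map $D_\theta$ is injective. Let $\Gamma_N$ be the ball of radius $N$ around $o$, and let $P^N(\theta)$ be the orthogonal projection onto $\{D_\theta g:\operatorname{supp}g\subset\Gamma_N\}$. These projections increase strongly to the projection $P(\theta)$ onto the closure $\mathcal S(\theta)$ of the range of $D_\theta$. Writing $P_{ee'}$ for the $d\times d$ blocks of $P$, we set
\begin{equation}\label{eq:q}
q_e(\theta):=\tr P_{ee}(\theta)=\sum_{e'}|P_{ee'}(\theta)|^2\in[0,d].
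\end{equation}
The function $q_e$ is Borel. A change of orientation only changes signs of blocks, so $q_e$ and $|P_{ee'}|$ are $\Gamma$-equivariant. They do not depend on $u$.

\begin{proposition}\label{prop:gauss}
Conditionally on $\theta$, the field $(x_v-\bar x)_{v\in\Gamma}$ is centered Gaussian, with a covariance that depends only on $\theta$ and $A_1,\dots,A_m$. Moreover,
\begin{equation}\label{eq:zq}
\E\bigl[|z_e|^2\,\big|\,\theta\bigr]=q_e(\theta).
\end{equation}
\end{proposition}

\begin{proof}
Let $\T_N$ be the $\sigma$-algebra generated by $\theta$ and $(x_v)_{v\notin\Gamma_N}$, and let $\T:=\bigcap_N\T_N$. By \eqref{eq:dens}, the conditional density of $(x_v)_{v\in\Gamma_N}$ given $\T_N$ is proportional to $\exp(-\frac12\sum|z_e|^2)$, where the sum runs over the edges meeting $\Gamma_N$. Put $h^N_v:=\E[x_v|\T_N]$. Given $\T_N$, the vector $D_\theta(x-h^N)$ is thus a standard Gaussian on the range of $P^N(\theta)$, and
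\begin{equation}\label{eq:harm}
\sum_{e=\{v,v'\}\ni v}(t_eA_e)^{-1}(h^N_{v'}-h^N_v)=0,\qquad v\in\Gamma_N .
\end{equation}
By reverse martingale convergence, $h_v^N\to h_v:=\E[x_v|\T]$ almost surely. So $h$ satisfies \eqref{eq:harm} at every vertex. Since $\Gamma$ preserves $\T$, the triple $(\theta,x,h)$ is invariant.

We claim that $h_v=\bar x$ for all $v$. Let $J_j:=(t_{e_j}A_j)^{-1}(h_{\sigma_j}-h_o)$. By Lemma \ref{lem:chain}(ii) and Jensen's inequality, $J_j\in L^{3/2}$ and $h_v\in L^3$. The element $\sigma_j$ exchanges the endpoints of $e_j$, so $\E[h_{\sigma_j}\cdot J_j]=-\E[h_o\cdot J_j]$. Therefore
\[
\sum_j\E\bigl[(h_{\sigma_j}-h_o)\cdot J_j\bigr]=-2\,\E\Bigl[h_o\cdot\sum_jJ_j\Bigr]=0 .
\]
Each term on the left is the expectation of a positive definite quadratic form in $h_{\sigma_j}-h_o$. Hence $h_{\sigma_j}=h_o$, and by invariance $h_v=h_o$ for all $v$.

The sequence $(x_{(\sigma_1\sigma_2)^k})_{k\ge0}$ is a stationary Markov chain with a strictly positive transition density, so it is ergodic. Its averages converge to $\bar x$ in $L^1$, and each of them has conditional expectation $h_o$ given $\T$. This proves the claim.

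For finitely supported $\xi:\Gamma\to\R^d$, let $C_N(\theta,\xi)$ be the conditional variance of $\sum_v\xi_v\cdot x_v$ given $\T_N$. It is determined by $D_\theta$ and $P^N(\theta)$, and it increases to a limit $C(\theta,\xi)$. Letting $N\to\infty$ gives
\[
\E\Bigl[\exp\Bigl(\mathrm i\sum_v\xi_v\cdot(x_v-\bar x)\Bigr)\Big|\,\T\Bigr]=\exp\bigl(-C(\theta,\xi)/2\bigr).
\]
The limit $C(\theta,\xi)$ is almost surely finite, because characteristic functions are continuous at $0$. This proves the first assertion. Finally,
\[
\E\bigl[|z_e|^2\,\big|\,\T_N\bigr]=\bigl|(2t_eA_e)^{-1/2}(h^N_{e^+}-h^N_{e^-})\bigr|^2+\tr P^N_{ee}(\theta)\longrightarrow q_e(\theta),
\]
which proves \eqref{eq:zq}.
\end{proof}

\section{The associated Langevin equation}\label{sec:SDE}

Define the drift
\begin{equation}\label{eq:drift}
b_e(\theta):=1-\frac d2-a_e\exp(\theta_e)+w_e'(\theta_e)+\frac12q_e(\theta).
\end{equation}
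It belongs to $L^2(\mu)$ by Lemma \ref{lem:chain}(ii). Given $S>0$ and independent standard Brownian motions $W=(W_e)_{e\in E}$, we consider
\begin{equation}\label{eq:SDE}
\theta_e(s)=\theta_e(0)+\int_0^sb_e(\theta(r))\,\dd r+\sqrt2\,W_e(s),\qquad e\in E,\ s\in[0,S].
\end{equation}
Solutions are understood to have continuous coordinates.

\begin{lemma}[Fokker--Planck equation]\label{lem:FP}
For finite $\Lambda\subset E$, $e\in\Lambda$ and $\Phi\in C_c^1(\R^\Lambda)$,
\[
\int(\partial_e\Phi+b_e\Phi)\,\dd\mu=0 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:dens}, the conditional density of $\theta_e$ given all other variables is proportional to
\[
\exp\Bigl(\bigl(1-\tfrac d2\bigr)\theta_e-a_e\exp(\theta_e)+w_e(\theta_e)-\tfrac12|z_e|^2\Bigr).
\]
For fixed positions, $\partial|z_e|^2/\partial\theta_e=-|z_e|^2$. Integrate by parts in $\theta_e$ and use \eqref{eq:zq}.
\end{proof}

\begin{lemma}[Variation of $q$]\label{lem:var}
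For $\theta\in\R^E$ and $\delta\in\ell^\infty(E)$,
\begin{equation}\label{eq:var}
q_e(\theta+\delta)-q_e(\theta)=\sum_{e'}c_{ee'}(\delta_{e'}-\delta_e),\qquad c_{ee'}:=\int_0^1|P_{ee'}(\theta+r\delta)|^2\,\dd r .
\end{equation}
Here $c_{ee'}=c_{e'e}\ge0$ and $\sum_{e'}c_{ee'}\le d$.
\end{lemma}

\begin{proof}
Let $M$ be the bounded operator of multiplication by $\delta$, and let $L_r$ be the restriction of $\exp(-rM/2)$ to $\mathcal S(\theta)$. The range of $L_r$ is $\mathcal S(\theta+r\delta)$. Thus $P=P(\theta+r\delta)=L_r(L_r^*L_r)^{-1}L_r^*$ is differentiable in $r$ in operator norm, and
\[
\frac{\dd P}{\dd r}=PMP-\frac12(MP+PM).
\]
Take the trace of the block $(e,e)$, use \eqref{eq:q}, and integrate in $r$.
\end{proof}

We use the following special case of \cite[Theorem 2.5]{Trevisan}.

\begin{proposition}[Superposition principle]\label{prop:SP}
Let $\nu$ be a probability measure on $\R^k$ and let $c\in L^1(\nu;\R^k)$. Suppose that $\int(\Delta\Phi+c\cdot\nabla\Phi)\,\dd\nu=0$ for all $\Phi\in C_c^2(\R^k)$. Then $\dd Y=c(Y)\,\dd s+\sqrt2\,\dd W$ has a weak solution on $[0,S]$ such that $Y(s)$ has law $\nu$ for all $s$.
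\end{proposition}

\begin{proposition}[Strong solutions]\label{prop:strong}
Let $\theta(0)$ have law $\mu$ and be independent of $W$. Almost surely, \eqref{eq:SDE} has exactly one solution. It is a $\Gamma$-equivariant Borel function of $(\theta(0),W)$, and $\theta(s)$ has law $\mu$ for every $s$.
\end{proposition}

\begin{proof}
\emph{Existence.} For finite $\Lambda\subset E$, let $b_e^\Lambda$ be the conditional expectation of $b_e$ under $\mu$ given the coordinates in $\Lambda$. Apply Lemma \ref{lem:FP} to $\partial_e\Phi$ and sum over $e\in\Lambda$. This shows that Proposition \ref{prop:SP} applies to the $\Lambda$-marginal of $\mu$ and the drift $(b_e^\Lambda)_{e\in\Lambda}$. Let $(\theta^\Lambda,W^\Lambda)$ be the resulting weak solution, extended by $0$ outside $\Lambda$.

For $e\in\Lambda$, the law of $\theta^\Lambda_e(0)$ is fixed and
\[
\E\int_0^S|b_e^\Lambda(\theta^\Lambda(r))|^2\,\dd r\le S\|b_e\|_{L^2(\mu)}^2 .
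\]
Hence every coordinate is tight in $C([0,S])$. Along a sequence $\Lambda\uparrow E$ we obtain a limit in law $(\theta,W)$. In this limit $\theta(s)$ has law $\mu$ for all $s$, and the $W_e$ are independent Brownian motions, independent of $\theta(0)$.

Given $\eta>0$, choose a bounded continuous function $c$ of finitely many coordinates with $\|b_e-c\|_{L^1(\mu)}\le\eta$. For large $\Lambda$ we also have $\|b_e^\Lambda-c\|_{L^1(\mu)}\le\eta$. By lower semicontinuity,
\[
\E\Bigl|\theta_e(s)-\theta_e(0)-\int_0^sc(\theta(r))\,\dd r-\sqrt2\,W_e(s)\Bigr|\le\eta s .
\]
Replacing $c$ by $b_e$ costs at most another $\eta s$. Since $\eta$ is arbitrary, \eqref{eq:SDE} holds almost surely.

\emph{Pathwise uniqueness.} Let $\theta$ and $\tilde\theta$ be two solutions with the same initial value and the same path $W$, and put $\delta:=\theta-\tilde\theta$. Since the exponential is increasing, for almost every $s$,
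\[
\frac{\dd}{\dd s}|\delta_e|\le|w_e'(\theta_e)-w_e'(\tilde\theta_e)|+\frac12|q_e(\theta)-q_e(\tilde\theta)| .
\]
The right-hand side is bounded uniformly in $e$, so $\|\delta(s)\|_\infty\le Cs$. Lemma \ref{lem:var} now bounds the right-hand side by $(\|w''\|_\infty+d)\|\delta(s)\|_\infty$. Gr\"onwall's lemma gives $\delta=0$.

\emph{Measurability.} The triples consisting of an initial value, a noise path and a solution form a $\Gamma$-invariant Borel subset of a Polish space. Its projection to the first two entries is injective. By the Lusin--Souslin theorem, the image is Borel and the inverse map is Borel. The inverse is equivariant by uniqueness. The first step shows that the image has full measure and that the marginals are $\mu$.
\end{proof}

\section{Proof of Theorem \ref{thm:unique}}\label{sec:unique}

Let $\psi(r):=\max\{-1,\min\{r,1\}\}$ and
\[
\mathsf d(r,\tilde r):=\psi(r-\tilde r)\bigl(\exp r-\exp\tilde r\bigr)\ge0 .
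\]
Since $1-\exp(-|r|)\ge|\psi(r)|/2$, we have
\begin{equation}\label{eq:coerc}
\psi(r-\tilde r)^2\le2\exp(R)\,\mathsf d(r,\tilde r)\quad\text{if }|r|\le R\text{ or }|\tilde r|\le R .
\end{equation}
Both main theorems are consequences of the next estimate.

\begin{proposition}[Coupling]\label{prop:coupling}
Let $w$ be supported in $[-R,R]$, and put $\eta:=\max_j\|w_j'\|_\infty$. Let $\mu$ and $\tilde\mu$ be the laws associated with a $w$-solution and a $0$-solution, respectively. Then
\[
\inf\sum_j\E\,\mathsf d(\theta_{e_j},\tilde\theta_{e_j})\le\frac{2m\exp(R)}{a^2}\,\eta^2,
\]
where the infimum is over invariant couplings $(\theta,\tilde\theta)$ of $\mu$ and $\tilde\mu$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Let $u$ and $\tilde u$ be positive solutions. Translate each of them so that its barycenter $\bar x$ is $0$. Proposition \ref{prop:coupling} with $w=0$ gives invariant couplings along which $\E\,\mathsf d(\theta_e,\tilde\theta_e)\to0$ for every edge $e$. The law of $\theta_e$ is fixed, so \eqref{eq:coerc} yields $\theta_e-\tilde\theta_e\to0$ in probability. Hence $\mu=\tilde\mu$.

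By Proposition \ref{prop:gauss}, the two chains have the same law. Comparing the densities \eqref{eq:edge} gives $f_j(u)=cf_j(\tilde u)$ for all $j$, with $c=(Z/\tilde Z)^{1/2}$. Applying $G_j$, we get $u=c\tilde u$. Since $f_j$ is homogeneous of degree $m-1$, it follows that $c^{m-1}=c$, so $c=1$.
\end{proof}

\subsection{Monotonicity of the drift}

\begin{lemma}\label{lem:mono}
For every invariant random pair $(\theta,\tilde\theta)\in\R^E\times\R^E$,
\begin{align}
\sum_j\E\bigl|q_{e_j}(\theta)-q_{e_j}(\tilde\theta)\bigr|&\le2d\sum_j\Pbb(\theta_{e_j}\ne\tilde\theta_{e_j}),\label{eq:rank}\\
\sum_j\E\bigl[\psi(\theta_{e_j}-\tilde\theta_{e_j})\bigl(q_{e_j}(\theta)-q_{e_j}(\tilde\theta)\bigr)\bigr]&\le0 .\label{eq:mono}
\end{align}
\end{lemma}

\begin{proof}
Let $\Pi$ be the coordinate projection onto the edges where $\theta$ and $\tilde\theta$ differ. For finitely supported $g$, the vector $D_\theta g-D_{\tilde\theta}g$ lies in the range of $\Pi$. Thus $\mathcal S(\theta)+\operatorname{ran}\Pi$ and $\mathcal S(\tilde\theta)+\operatorname{ran}\Pi$ have the same closure. Let $\hat P$ be the projection onto it.

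The operator $\hat P-P(\theta)$ is the projection onto the closure of the range of $Y:=(I-P(\theta))\Pi$. Let $U$ be the partial isometry in the polar decomposition of $Y$. It is the strong limit of $Y(Y^*Y+1/k)^{-1/2}$, so its block norms are measurable and equivariant. We have $UU^*=\hat P-P(\theta)$ and $U^*U\le\Pi$. Applying \eqref{eq:MTP} to $|U_{ee'}|^2$ gives
\[
\sum_j\E\tr\bigl(\hat P-P(\theta)\bigr)_{e_je_j}=\sum_j\E\tr(U^*U)_{e_je_j}\le d\sum_j\Pbb(\theta_{e_j}\ne\tilde\theta_{e_j}).
\]
The same bound holds for $\hat P-P(\tilde\theta)$. Both operators are nonnegative, so \eqref{eq:rank} follows from the triangle inequality.

For \eqref{eq:mono}, let $\delta$ be $\theta-\tilde\theta$ truncated coordinatewise to $[-K,K]$, where $K\ge1$. Then $\psi(\delta_e)=\psi(\theta_e-\tilde\theta_e)$. Apply Lemma \ref{lem:var} at $\tilde\theta$ and symmetrize by \eqref{eq:MTP}; all sums converge absolutely. We obtain
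\begin{multline*}
\sum_j\E\bigl[\psi(\delta_{e_j})\bigl(q_{e_j}(\tilde\theta+\delta)-q_{e_j}(\tilde\theta)\bigr)\bigr]\\
=-\frac12\sum_j\E\sum_{e'}c_{e_je'}(\delta_{e_j}-\delta_{e'})\bigl(\psi(\delta_{e_j})-\psi(\delta_{e'})\bigr)\le0 .
\end{multline*}
By \eqref{eq:rank} for the pair $(\theta,\tilde\theta+\delta)$, we have $q_{e_j}(\tilde\theta+\delta)\to q_{e_j}(\theta)$ in $L^1$ as $K\to\infty$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coupling}}

Take independent $\theta(0)\sim\mu$, $\tilde\theta(0)\sim\tilde\mu$ and $W$. Let $\theta(s)$ and $\tilde\theta(s)$ be the solutions from Proposition \ref{prop:strong} for the weights $w$ and $0$, both driven by $W$. For every $s$, the pair $(\theta(s),\tilde\theta(s))$ is an invariant coupling of $\mu$ and $\tilde\mu$.

Put $\delta:=\theta-\tilde\theta$ and $\Psi(r):=\int_0^r\psi$, so that $0\le\Psi(r)\le|r|$. The noise cancels in $\delta$, and for almost every $s$,
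\[
\frac{\dd}{\dd s}\Psi(\delta_e)=-a_e\mathsf d(\theta_e,\tilde\theta_e)+\psi(\delta_e)w_e'(\theta_e)+\frac12\psi(\delta_e)\bigl(q_e(\theta)-q_e(\tilde\theta)\bigr).
\]
The second term vanishes unless $|\theta_e|\le R$. By \eqref{eq:coerc} and Young's inequality, it is at most $\frac a2\mathsf d(\theta_e,\tilde\theta_e)+\exp(R)\eta^2/a$. We integrate over $[0,S]$, take expectations and sum over $e=e_1,\dots,e_m$. By \eqref{eq:mono}, the last term gives a nonpositive contribution. Therefore
\[
\frac a2\int_0^S\sum_j\E\,\mathsf d\bigl(\theta_{e_j}(s),\tilde\theta_{e_j}(s)\bigr)\,\dd s\le\sum_j\E|\delta_{e_j}(0)|+\frac{m\exp(R)\eta^2}a\,S .
\]
The first term on the right is finite by Lemma \ref{lem:chain}(ii) and does not depend on $S$. Divide by $S$ and let $S\to\infty$.\qed

\section{Proof of Theorem \ref{thm:nondeg}}\label{sec:nondeg}

Let $A_j=\kappa_jI$, and let $u$ be a positive solution with $\bar x=0$. Write $G:=\operatorname{diag}(G_j)$, $f:=(f_j(u))_j$ and $B:=Df(u)$. The matrix $B(x)$ is symmetric, with zero diagonal and positive off-diagonal entries. Moreover, $Bu=(m-1)f$. By Lemma \ref{lem:decay}, both $B$ and the function $\varphi$ in Theorem \ref{thm:nondeg} are $O(\exp(-2\varepsilon|x|))$, and \eqref{eq:lin} reads $\varphi=GB\varphi$.

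The theorem follows by combining the next two lemmas.

\begin{lemma}\label{lem:nonradial}
The function $u$ is radial, and $\varphi$ is the sum of a radial solution of \eqref{eq:lin} and a linear combination of $\partial_1u,\dots,\partial_du$.
\end{lemma}

\begin{lemma}\label{lem:radial}
The only radial solution of \eqref{eq:lin} that tends to $0$ at infinity is $0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:nonradial}]
We first show that each $u_j$ is radial and nonincreasing in $|x|$. In the proof of Proposition \ref{prop:gauss}, condition on $\T_N$ and integrate out all vertices of $\Gamma_N$ other than $o$ and $\sigma_j$. The two sides of $e_j$ interact only through this edge. Hence the centered law of $(x_o,x_{\sigma_j})$ has density proportional to
\[
\exp\Bigl(-\frac{|x-y|^2}{4\kappa_jt_{e_j}}-\alpha_N|x|^2-\alpha_N'|y|^2\Bigr),\qquad\alpha_N,\alpha_N'\ge0 .
\]
The covariances increase to a finite limit. So the conditional density of $(x_o,x_{\sigma_j})$ given $\theta$ has the same form, with limiting coefficients $\alpha,\alpha'\ge0$. Condition on $t_{e_j}$ and compare with \eqref{eq:edge}. This shows that $f_j(x)f_j(y)$ agrees almost everywhere with a positive mixture of the functions $\exp(-\alpha|x|^2-\alpha'|y|^2)$. Thus $f_j$ is radial and nonincreasing, and so is $u_j=G_jf_j$.

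Fix a unit vector $\omega$. Let $x\mapsto x^\omega$ be the reflection in $\omega^\perp$, and let $H:=\{x\cdot\omega>0\}$. On functions that are odd under this reflection, $G_j$ acts through the kernel
\[
G^\omega_j(x,y):=\int_0^\infty\exp(-a_jt)\bigl(p_j(t,x-y)-p_j(t,x-y^\omega)\bigr)\dd t,\qquad x,y\in H,
\]
which is symmetric and strictly positive. Since the off-diagonal entries of $B$ are positive, a nonzero nonnegative solution of $\chi=G^\omega B\chi$ has all components strictly positive in $H$. Differentiating $u=Gf$ shows that $\zeta:=-\partial_\omega u$ is such a solution.

Let $\chi$ be any bounded continuous solution on $H$. Taking absolute values componentwise, we have $|\chi|\le G^\omega B|\chi|$. On the other hand, with integrals over $H$,
\[
\langle B\zeta,G^\omega B|\chi|\rangle=\langle\zeta,B|\chi|\rangle=\langle B\zeta,|\chi|\rangle .
\]
Hence $|\chi|=G^\omega B|\chi|$. So either $\chi=0$, or no component of $\chi$ has a zero in $H$. Apply this to $\chi-c\zeta$, with $c$ chosen so that the first component vanishes at some point. We get $\chi=c\zeta$.

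Subtract from $\varphi$ its $L^2$ projection onto the span of the $\partial_ku$, which are decaying solutions of \eqref{eq:lin}. For every $\omega$, the odd part of the remainder is a multiple of $\partial_\omega u$ and is orthogonal to it. The remainder is therefore invariant under all reflections, so it is radial.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:radial}]
Let $X$ be the Banach space of continuous radial functions $g:\R^d\to\R^m$ with $\sup_x\exp(\varepsilon|x|)|g(x)|<\infty$. By \eqref{eq:expmom}, $GB$ maps the unit ball of $X$ to functions that are uniformly Lipschitz and uniformly $O(\exp(-2\varepsilon|x|))$. Thus $GB$ is compact on $X$, and $\mathcal N:=\ker(I-GB)$ is finite-dimensional. We must show that $\mathcal N=\{0\}$.

The map $\varphi\mapsto B\varphi$ is injective on $\mathcal N$. By the symmetry of $G$ and $B$ and the Fredholm alternative,
\begin{equation}\label{eq:range}
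\operatorname{ran}(I-GB)=\{g\in X:\langle g,B\varphi\rangle=0\text{ for all }\varphi\in\mathcal N\}.
\end{equation}

\emph{Step 1: a pairing.} For $\varphi\in\mathcal N$ and $w\in C_c^\infty(\R;\R^m)$, put
\[
[\varphi,w]:=\sum_j\int_0^\infty w_j(\log t)\exp(-a_jt)\bigl\langle(B\varphi)_j,\,p_j(t,\cdot)*f_j\bigr\rangle\,\dd t .
\]
Suppose that $[\varphi,w]=0$ for all $w$. Then, for all $j$ and $t>0$, the radial Fourier transforms satisfy
\[
\int_0^\infty\exp(-\kappa_jtr^2)\,\widehat{(B\varphi)_j}(r)\,\widehat{f_j}(r)\,r^{d-1}\,\dd r=0 .
\]
By the injectivity of the Laplace transform, $\widehat{(B\varphi)_j}\,\widehat{f_j}=0$. The function $\widehat{f_j}$ is analytic and not identically zero. Hence $B\varphi=0$, and so $\varphi=0$. Consequently there is a subspace $\mathcal W\subset C_c^\infty(\R;\R^m)$ with $\dim\mathcal W=\dim\mathcal N$ such that the pairing is nondegenerate on $\mathcal N\times\mathcal W$.

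\emph{Step 2: a curve of $w$-solutions.} The map
\[
\mathcal F:X\times\mathcal W\to X,\qquad\mathcal F(g,w):=\bigl(g_j-G_j^wf_j(g)\bigr)_j,
\]
is smooth and vanishes at $(u,0)$. At this point $D_g\mathcal F=I-GB$ and $\langle D_w\mathcal F\,w,B\varphi\rangle=-[\varphi,w]$. By \eqref{eq:range} and Step 1, $D\mathcal F(u,0)$ is surjective with kernel $\mathcal N\times\{0\}$. Fix $\varphi\in\mathcal N$. The implicit function theorem gives zeros $(u^\tau,w^\tau)$ of $\mathcal F$ with
\[
u^\tau=u+\tau\varphi+O(\tau^2),\qquad w^\tau=O(\tau^2)\qquad\text{as }\tau\to0 .
\]

We check that $u^\tau$ is positive for small $\tau$. Given $\lambda>0$, there is a ball such that, for all small $\tau$, every $u^\tau_j$ is positive inside it and bounded by $\lambda$ in absolute value outside it. Let $n_\tau$ be the supremum of the negative parts of the $u_j^\tau$. A negative product has a negative factor, so $f_j(u^\tau)\ge-n_\tau\lambda^{m-2}$ everywhere. The equation then gives $n_\tau\le Cn_\tau\lambda^{m-2}$, with $C$ independent of $\lambda$. For small $\lambda$ this forces $n_\tau=0$. Since the kernels are positive, $u^\tau$ is a $w^\tau$-solution.

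\emph{Step 3: comparison of lifetimes.} Let $\mu^\tau$ be the law associated with $u^\tau$, and let $Z_\tau:=\int\prod_ju_j^\tau\,\dd x$. Choose $R$ such that all elements of $\mathcal W$ are supported in $[-R,R]$, and fix $g\in\mathcal W$. By \eqref{eq:coerc},
\[
|g_j(r)-g_j(\tilde r)|\le C\,\mathsf d(r,\tilde r)^{1/2}\quad\text{for all }r,\tilde r\in\R .
\]
Put $I(\tau):=\sum_j\int g_j(\theta_{e_j})\,\dd\mu^\tau$. Proposition \ref{prop:coupling} with $\eta=O(\tau^2)$ and the Cauchy--Schwarz inequality give $I(\tau)-I(0)=O(\tau^2)$. On the other hand, by \eqref{eq:edge},
\[
I(\tau)=\frac1{Z_\tau}\sum_j\int_0^\infty g_j(\log t)\exp\bigl(-a_jt+w_j^\tau(\log t)\bigr)\bigl\langle f_j(u^\tau),\,p_j(t,\cdot)*f_j(u^\tau)\bigr\rangle\,\dd t .
\]
The derivative of $Z_\tau$ at $0$ is $\langle f,\varphi\rangle$. It vanishes because $m\ge3$ and
\[
\langle f,\varphi\rangle=\langle f,GB\varphi\rangle=\langle Bu,\varphi\rangle=(m-1)\langle f,\varphi\rangle .
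\]
Therefore $0=I'(0)=2[\varphi,g]/Z$. As $g\in\mathcal W$ was arbitrary, $\varphi=0$.
\end{proof}

\section{Examples of wave-mixing systems}\label{sec:ex}

\begin{example}[Quadratic media]\
\begin{enumerate}[(a)]
\item The three-wave system \eqref{eq:TW} is \eqref{eq:sys} with $m=3$ and $A_j=I$. Both theorems apply for all $a_1,a_2,a_3>0$.
\item If $(u,v)$ solves \eqref{eq:SHG}, then $(u/\sqrt2,u/\sqrt2,v)$ solves \eqref{eq:TW} with $(a_1,a_2,a_3)=(1,1,\beta)$. The same substitution maps solutions of the linearized equations to solutions of \eqref{eq:lin}. Thus uniqueness and nondegeneracy hold for every $\beta>0$.
\item Spatiotemporal solitons with anomalous dispersion at both frequencies solve
\[
-\Delta u+u=uv,\qquad-(\partial_1^2+\dots+\partial_{d-1}^2+\kappa\,\partial_d^2)v+\beta v=\tfrac12u^2 ,
\]
where $\kappa>0$. For $\kappa\ne1$ and $d\ge2$, no linear change of variables makes both operators isotropic. Theorem \ref{thm:unique} gives uniqueness for all $\kappa,\beta>0$.
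\end{enumerate}
\end{example}

\begin{example}[General monomials]
Let $\alpha_1,\dots,\alpha_k$ be positive integers with sum $m\ge3$, and let $c_1,\dots,c_k>0$. Consider
\[
-\Delta_iv_i+a_iv_i=\frac{c_i}{v_i}\,v_1^{\alpha_1}\cdots v_k^{\alpha_k},\qquad i=1,\dots,k .
\]
Define $\lambda>0$ by $\lambda^{m-2}\prod_ic_i^{\alpha_i}=1$, put $u_i:=v_i/\sqrt{c_i\lambda}$, and repeat $u_i$ exactly $\alpha_i$ times. The resulting $m$-tuple solves \eqref{eq:sys}. Hence positive solutions are unique up to translations, and they are nondegenerate if the $A_i$ are multiples of the identity. This covers the purely resonant models of higher-harmonic generation and of four-wave mixing. For $k=1$ one recovers Kwong's theorem for integer exponents.
\end{example}

\end{document}
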